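# Prime-free translates and the least prime in an arithmetic progression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P(q)$ be the largest of the least primes in the reduced residue classes modulo $q$. We prove that $P(q)\gg\varphi(q)\log q\log\log q$ for every large $q$. In particular, $P(q)/(\varphi(q)\log q)\to\infty$, with no exceptional moduli. For each fixed $\lambda$, a positive proportion of the reduced classes contain no prime up to $\lambda\varphi(q)\log q$.

Both statements follow from a general theorem that counts the prime-free translates of a set of shifts. The same theorem proves Ruzsa's conjecture on sets whose sum with the primes has density one.

## 1. Introduction

We write $\log_j$ for the $j$-fold iterated logarithm and $\omega(q)$ for the number of distinct prime factors of $q$. The letters $c,C$ denote positive absolute constants, which may differ between statements.

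### 1.1. The least prime in a progression

For $(a,q)=1$, let $p(q,a)$ be the least prime congruent to $a$ modulo $q$, and put $P(q)=\max_a p(q,a)$. The prime number theorem gives $P(q)\ge(1+o(1))\varphi(q)\log q$. Granville and Pomerance [5] conjectured that $P(q)\gg\varphi(q)\log^2q$ for all $q$. Even the weaker statement

$$\frac{P(q)}{\varphi(q)\log q}\longrightarrow\infty\qquad(q\to\infty)\tag{1}$$

has remained open; see the introduction of [7]. The best earlier results known to me are the following.

* **All moduli.** Pomerance [12] proved in 1980 that the lower limit of the ratio in (1) is at least $e^\gamma$.
* **Moduli with few prime factors.** Pomerance also proved (1) outside a set of moduli of density zero. Li, Pratt and Shakan [7] proved
$$P(q)\gg\varphi(q)\log q\,\frac{\log_2q\log_4q}{\log_3q}$$
when $\omega(q)\le\exp\big((\tfrac12-\varepsilon)\log_2q\log_4q/\log_3q\big)$.
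* **Many classes.** Erdős [3] proved that, for some $c>0$ and infinitely many $q$, there are $\gg\varphi(q)$ classes with $p(q,a)>(1+c)\varphi(q)\log q$. He asked whether this holds for all large $q$ [1, Problem 971].

The known cases of (1) are proved by covering the first terms of a progression with congruences modulo primes $p\le\log q$ that do not divide $q$. When $q$ is a primorial, there are essentially no such primes. Our main result has no restriction on $q$.

**Theorem 1.** *For every sufficiently large $q$ and every $1\le\lambda\le c\log_2q$,*

$$\#\{a\bmod q:\ (a,q)=1,\ p(q,a)>\lambda\varphi(q)\log q\}\ \ge\ \exp(-e^{C\lambda})\,\varphi(q).$$

*In particular, every sufficiently large $q$ satisfies*

$$P(q)\gg\varphi(q)\log q\log_2q\gg q\log q.$$

This proves (1). It also answers Erdős's question with an arbitrarily large constant in place of $1+c$. It does not reach the conjectured order $\varphi(q)\log^2q$.

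For the moduli treated in [7], which have density one, we gain a further factor.

**Theorem 2.** *If $q$ is large and $\omega(q)\le\exp\big(\log_2q\log_4q/(2\log_3q)\big)$, then*

$$P(q)\gg\varphi(q)\log q\,\frac{(\log_2q)^2\log_4q}{(\log_3q)^2}.$$

### 1.2. Arbitrary sets of shifts

Theorem 1 is a special case of the following result.

**Theorem 3.** *Let $N$ be a sufficiently large integer, let $1\le\lambda\le c\log_2N$, and let $\mathcal H$ be a set of nonzero integers in $[-N^2,N^2]$. Call $n$* good *if $|n+h|$ is composite for every $h\in\mathcal H$.*

*(a) Suppose that $1\le q\le N$ and $|\mathcal H|\le\lambda\frac{\varphi(q)}q\log N$. Then any $N$ consecutive integers include at least $\exp(-e^{C\lambda})\frac{\varphi(q)}qN$ good integers coprime to $q$.*

*(b) Suppose that $\sum_{h\in\mathcal H}|h|/\varphi(|h|)\le\lambda\log N$. Then at least $\exp(-e^{C\lambda})\pi(N)$ primes up to $N$ are good.*

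Let $\mathbb P$ be the set of primes. For a set $\mathcal B$ of positive integers, put $B(N)=|\mathcal B\cap[1,N]|$. Ruzsa [15, Conjecture 1] conjectured that $B(N)/\log N\to\infty$ whenever $\mathbb P+\mathcal B$ has density one.

Under the stronger assumption that $\mathbb P+\mathcal B$ contains all large integers, Ruzsa proved $\liminf B(N)/\log N\ge e^\gamma$, and Radomskii [14] recently proved $B(N)\gg\log N\log_2N$. Radomskii notes that his argument does not establish the density-one conjecture.

**Corollary 4.** *If $N$ is large and $B(N)\le\lambda\log N$, where $1\le\lambda\le c\log_2N$, then at least $\exp(-e^{C\lambda})N$ integers in $[1,N]$ lie outside $\mathbb P+\mathcal B$. Consequently, Ruzsa's Conjecture 1 is true.*

The conclusion $B(N)/\log N\to\infty$ is best possible. For every function $\psi\to\infty$, Ruzsa [15] constructed a set $\mathcal B$ with $B(N)=O(\psi(N)\log N)$ for which $\mathbb P+\mathcal B$ has density one.

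**Corollary 5.** *(i) For large $N$ and $1\le\lambda\le c\log_2N$, at least $\exp(-e^{C\lambda})\pi(N)$ primes up to $N$ have no other prime within distance $\lambda\log N$.*

*(ii) The primes $p$ such that $p-m!$ is composite whenever $1\le m!<p$ have positive lower density in the primes.*

OpenAI [11] proved that, for each fixed $\lambda$, a positive proportion of prime gaps exceed $\lambda\log p$. Part (i) is a two-sided, quantitative version in which $\lambda$ may grow. Part (ii) answers Erdős's question whether there are infinitely many such primes ([6, A2], [1, Problem 1059]).

### 1.3. Method and credit

The starting point is the short-translate construction of OpenAI [10], as developed by Radomskii [13]. One takes a divisor sum that vanishes at integers with no prime factor in a given range, multiplies its shifts, truncates the product, and squares. The truncation is analogous to the simplex cutoff of Maynard [8]. In [10, 13, 14], this weight is used to find one prime-free translate.

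To count translates, we bound the fourth moment of the truncated product, as is done for intervals of logarithmic length in [11]. Following [14], we discard auxiliary primes that divide a difference of shifts. Two further ingredients make the estimates uniform in the shifts and in $\lambda$.

1. We build the divisor sum from martingale differences, using the block truncations of the Brun–Hooley sieve [4]. Only $O(\lambda)$ differences, at the largest scales, are used. The fourth moment is then bounded in terms of $\lambda$ alone.
2. We compute in a model where the shifts are independent. The true local densities are recovered exactly by conditioning on an event of probability $1-o(1)$.

The proofs of Theorem 1 and Corollary 4 use nothing about primes beyond the estimates of Chebyshev and Mertens.

## 2. A covering proposition

**Proposition 6.** *There are absolute constants $c_0,C_0>0$, with $c_0C_0\le\frac12$, such that the following holds for all large $N$. Put $x=\log N$. Let $1\le\lambda\le c_0\log x$, and let $h_1,\dots,h_k$ be distinct nonzero integers in $[-N^2,N^2]$, where*

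$$k\le\lambda x/\log x.$$

*Let $\mathcal A$ be a finite set of integers. Suppose that, for some $X>0$, some $\delta\in\{0,1\}$ and some integer $1\le r\le N$,*

$$\sum_d\ \max_{(a,d)=1}\left|\#\{n\in\mathcal A:n\equiv a\ (\mathrm{mod}\ d)\}-\frac{X}{\prod_{p\mid d}(p-\delta)}\right|\le X\exp(-x^{1/4}).\tag{2}$$

*Here $d$ runs over the squarefree integers $1\le d\le N^{1/4}$ that are coprime to $r$ and have no prime factor up to $x^{10}$.*

*Then, for at least $X\exp(-e^{C_0\lambda})$ elements $n\in\mathcal A$, each of $n+h_1,\dots,n+h_k$ is divisible by a prime $p\le N^{1/100}$.*

The case $k=0$ follows from the term $d=1$ of (2), so assume $k\ge1$. All $o(1)$ terms below refer to $N\to\infty$ and are uniform in the other data.

### 2.1. Parameters

Let $M\ge100$ be a large absolute constant. It will be chosen in terms of the constant $A$ of Lemma 7, which does not depend on $M$. Put

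$$c_0=\frac1{20M},\quad C_0=3M,\quad L=\lceil M\lambda\rceil,\quad T=\frac{x}{100},\quad z=x^{10},\quad \ell_j=2^j\log z.$$

Then $M\le L\le2M\lambda\le\frac1{10}\log x$, and $k\le x$. Define the integer $J$ by

$$\frac{x}{2L}<\ell_J\le\frac xL.$$

We have $\ell_J\le T$, and $L\le J\le2\log x$ for large $N$. Also

$$k2^{-J}=\frac{k\log z}{\ell_J}\le20\lambda L\le\frac{20L^2}{M}.\tag{3}$$

Let

$$\Delta=r\prod_i|h_i|\prod_{i<i'}|h_i-h_{i'}|.$$

Since $\log\Delta\ll x^3$, this integer has $O(x^3)$ prime factors. For $1\le j\le J$, put

$$\mathcal P_j=\{p\nmid\Delta:\ \ell_{j-1}<\log p\le\ell_j\},\qquad\mathcal P=\bigcup_{j=1}^J\mathcal P_j.$$

All these primes lie in $(z,N^{1/100}]$. Set

$$\theta_p=\frac1{p-\delta-k+1},\qquad\mu_j=\sum_{p\in\mathcal P_j}\theta_p.$$

We have $\theta_p=1/p+O(x/p^2)$, and the primes $p>z$ dividing $\Delta$ have reciprocal sum $O(x^{-7})$. Mertens' theorem therefore gives $\mu_1+\dots+\mu_j=j\log2+o(1)$, uniformly for $j\le J$. Hence

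$$\tfrac12\le\mu_j\le1,\qquad e^{-\mu_1-\dots-\mu_{j-1}}\le4\cdot2^{-j}\qquad(1\le j\le J).\tag{4}$$

### 2.2. One shift

Let $\xi=(\xi_p)_{p\in\mathcal P}$ have independent $\{0,1\}$-valued coordinates with $\mathbb E\xi_p=\theta_p$. The variable $\xi_p$ models divisibility by $p$. Put $Y_j=\sum_{p\in\mathcal P_j}\xi_p$, and define polynomials

$$b_m(t)=\prod_{s=1}^m\Big(1-\frac ts\Big),\qquad
g_j(\xi)=\Big(1-\frac{Y_j}{\mu_j}\Big)\prod_{\nu=1}^{j-1}b_{j-\nu}(Y_\nu)\quad(1\le j\le J).$$

**Lemma 7.** *We have $g_j(0)=1$, and the random variables $1,g_1,\dots,g_J$ are pairwise orthogonal. There is an absolute constant $A$ such that*

$$\mathbb E|g_j|^\alpha\le A2^{-j}\qquad(1\le j\le J,\ 1\le\alpha\le8).$$

*Proof.* The first claim is clear. The factor $1-Y_j/\mu_j$ has mean zero and is independent of $Y_1,\dots,Y_{j-1}$. These variables determine the other factors of $g_j$, as well as $g_1,\dots,g_{j-1}$. This proves orthogonality.

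For an integer $t\ge0$, we have $b_m(0)=1$, $b_m(t)=0$ if $1\le t\le m$, and $|b_m(t)|=\binom{t-1}m\le2^t$ if $t>m$. Thus

$$|b_m(t)|^\alpha\le\mathbf 1_{t=0}+2^{9t-m}.$$

Also $\Pr(Y_\nu=0)\le e^{-\mu_\nu}$ and

$$\mathbb E\,2^{9Y_\nu}=\prod_{p\in\mathcal P_\nu}(1+511\theta_p)\le e^{511}.$$

Consequently

$$\mathbb E|b_m(Y_\nu)|^\alpha\le e^{-\mu_\nu}\big(1+e^{512}2^{-m}\big).$$

Finally, $|1-Y_j/\mu_j|\le\max(1,2Y_j)\le2^{Y_j}$. Independence and (4) give

$$\mathbb E|g_j|^\alpha\le e^{511}\cdot4\cdot2^{-j}\prod_{m\ge1}\big(1+e^{512}2^{-m}\big),$$

and the product converges. ∎

Let $\mathcal J=\{J-L+1,\dots,J\}$. Define functions $u_j$ and *costs* $\kappa_j$ by

$$u_0=1,\quad\kappa_0=0,\qquad u_j=-g_j/L,\quad\kappa_j=\ell_j\quad(j\in\mathcal J).$$

With $j$ ranging over $\{0\}\cup\mathcal J$, put

$$f=\sum_ju_j,\qquad v_j=\mathbb Eu_j^2,\qquad V=\mathbb Ef^2=\sum_jv_j\ge1.$$

Lemma 7 gives

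$$f(0)=0,\qquad\|f\|_8\ll1,\qquad v_j\le A2^{-j}L^{-2}\quad(j\in\mathcal J).\tag{5}$$

### 2.3. The truncated product

Let $\xi_i=(\xi_{i,p})_{p\in\mathcal P}$, for $1\le i\le k$, be independent copies of $\xi$. For a tuple $\mathbf j$ with entries in $\{0\}\cup\mathcal J$, let $\kappa(\mathbf j)$ be the sum of the costs of its entries. Define

$$W=\prod_{i=1}^kf(\xi_i),\qquad
R=\sum_{\substack{\mathbf j\in(\{0\}\cup\mathcal J)^k\\ \kappa(\mathbf j)\le T}}\ \prod_{i=1}^ku_{j_i}(\xi_i).$$

Thus $R$ is a truncation of the expansion of $W$. Let $R_i$ be the polynomial obtained from $R$ by setting $\xi_i=0$.

**Lemma 8.** *If $M$ is large enough, then*

$$\mathbb E(W-R)^2\le e^{-L/200}V^k,\qquad\mathbb ER_i^2\le e^{-L/200}V^k,\qquad\mathbb ER^4\le\exp(e^L).$$

*Proof.* Since $e^t\le1+2t$ on $[0,1]$, (5) gives

$$\sum_jv_je^{\kappa_j/\ell_J}\le V+2\sum_{j\in\mathcal J}\frac{A2^{-j}}{L^2}\,2^{j-J}=V+\frac{2A2^{-J}}L.$$

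Now use $V\ge1$, $T/\ell_J\ge L/100$ and (3). For tuples of any fixed length $m\le k$,

$$\begin{aligned}
\sum_{\kappa(\mathbf j)>T-\ell_J}\ \prod_{i=1}^mv_{j_i}
&\le e^{1-T/\ell_J}\Big(\sum_jv_je^{\kappa_j/\ell_J}\Big)^m\\
&\le V^k\exp\Big(1-\frac L{100}+\frac{40AL}M\Big)\le e^{-L/200}V^k.
\end{aligned}\tag{6}$$

The products $\prod_iu_{j_i}(\xi_i)$ are pairwise orthogonal, with squared norms $\prod_iv_{j_i}$. Hence (6) with $m=k$ proves the first bound.

For the second, fix the tuple $\mathbf j'$ of indices in the coordinates other than $i$. The coefficient of the corresponding product in $R_i$ is

$$\sum_{j:\ \kappa_j\le T-\kappa(\mathbf j')}u_j(0).$$

This lies in $[0,1]$, because $u_0(0)=1$, the other $L$ values are $-1/L$, and a nonempty sum includes $j=0$. If $\kappa(\mathbf j')\le T-\ell_J$, then every $j$ occurs and the coefficient is $f(0)=0$. So (6) with $m=k-1$ proves the second bound.

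For the third, put $\Gamma=L^{-1}\sum_{j\in\mathcal J}|g_j|$. Then $|R|\le\prod_i(1+\Gamma(\xi_i))$. Convexity and Lemma 7 give $\mathbb E\Gamma^\alpha\le A2^{L-J}$ for $\alpha=1,2,3,4$. By (3),

$$\mathbb ER^4\le\big(1+15A2^{L-J}\big)^k\le\exp\big(300AL^22^L\big)\le\exp(e^L),$$

since $L\ge M$ is large. ∎

Define

$$\Phi=R^2-\sum_{i=1}^kg_J(\xi_i)^2R_i^2.$$

If $\xi_i=0$ for some $i$, then $g_J(\xi_i)=1$ and $R_i=R$, so $\Phi\le0$. Therefore, at every point,

$$\Phi\le R^2\,\mathbf 1\{\xi_i\ne0\text{ for all }i\}.\tag{7}$$

### 2.4. Conditioning

Let $G$ be the event that, for each $p\in\mathcal P$, at most one of $\xi_{1,p},\dots,\xi_{k,p}$ equals $1$.

**Lemma 9.** *If $M$ and then $N$ are large enough, then*

$$\mathbb E(\Phi\mid G)\ge\tfrac45,\qquad\mathbb E(R^4\mid G)\le2\exp(e^L).$$

*Proof.* We have $\Pr(G^c)\le k^2\sum_p\theta_p^2=o(1)$. The second assertion therefore follows from Lemma 8.

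Hölder's inequality and (5) give $\mathbb E(f^2\xi_p)\le\|f\|_8^2\,\theta_p^{3/4}\ll\theta_p^{3/4}$. By a union bound and independence,

$$\mathbb E(W^2\mathbf 1_{G^c})\le\sum_{i<i'}\sum_{p}\mathbb E(W^2\xi_{i,p}\xi_{i',p})
\ll k^2V^k\sum_p\theta_p^{3/2}\ll x^{-3}V^k.$$

Since $\|W\|_2=V^{k/2}$, Lemma 8 now gives

$$\|R\mathbf 1_G\|_2\ge\|W\|_2-\|W\mathbf 1_{G^c}\|_2-\|W-R\|_2\ge0.9\,V^{k/2}.$$

The variable $R_i$ is independent of $\xi_i$. Lemmas 7 and 8, together with (3), give

$$\sum_i\mathbb E\big(g_J(\xi_i)^2R_i^2\big)\le kA2^{-J}e^{-L/200}V^k\le20AL^2e^{-L/200}V^k\le0.01\,V^k.$$

Hence $\mathbb E(\Phi\mathbf 1_G)\ge(0.81-0.01)V^k\ge\frac45$, which proves the first assertion. ∎

The event $G$ is an intersection of events that each involve a single prime. Conditionally on $G$, the vectors $(\xi_{i,p})_{i\le k}$ therefore remain independent as $p$ varies. Our choice of $\theta_p$ gives exactly

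$$\Pr(\xi_{i,p}=1\mid G)=\frac{\theta_p(1-\theta_p)^{k-1}}{(1-\theta_p)^k+k\theta_p(1-\theta_p)^{k-1}}=\frac1{\theta_p^{-1}+k-1}=\frac1{p-\delta}.\tag{8}$$

### 2.5. Passing to the integers

For a polynomial $F$ in the variables $\xi_{i,p}$, write $F[n]$ for its value at $\xi_{i,p}=\mathbf 1_{p\mid n+h_i}$.

**Lemma 10.** *For $F=\Phi$ and for $F=R^4$,*

$$\sum_{n\in\mathcal A}F[n]=X\,\mathbb E(F\mid G)+o(X).$$

*Proof.* Define the *modulus* of a monomial to be the product of the distinct primes occurring in it.

*Size of the moduli.* A monomial of $g_j$ has modulus $d$ with

$$\log d\le\ell_j+\sum_{\nu<j}(j-\nu)\ell_\nu\le\ell_j\Big(1+\sum_{m\ge1}m2^{-m}\Big)=3\ell_j.$$

The monomials of $R$, $R_i$ and $g_J$ therefore have modulus at most $e^{3T}$. Those of $F$ have modulus at most $e^{12T}\le N^{1/4}$. Every such modulus occurs in the sum (2).

*Size of the coefficients.* Fix such a modulus $d$. For a polynomial $U$, let $\|U\|_{(d)}$ be the sum of the absolute values of its coefficients after all variables $\xi_{i,p}$ with $p\nmid d$ have been set to zero. This quantity is subadditive and submultiplicative.

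Each $g_j$ is a product of at most $J^2$ linear factors $1-Y_\nu/s$ with $s\ge\frac12$. Each factor has $\|\cdot\|_{(d)}\le1+2\omega(d)\le x$. Thus $\|g_j\|_{(d)}\le x^{J^2}$.

Every nonzero cost is at least $2^{1-L}\ell_J>x/(L2^L)$. A tuple with $\kappa(\mathbf j)\le T$ therefore has at most $m:=L2^L$ nonzero entries, and $m\le x^{1/10}$ because $L\le\frac1{10}\log x$. There are at most $(kL+1)^m\le x^{2m}$ such tuples. It follows that $R$, $R_i$ and $g_J$ all have $\|\cdot\|_{(d)}\le x^{m(J^2+2)}$. Hence

$$\|F\|_{(d)}\le(k+1)\,x^{4m(J^2+2)}\le\exp(x^{1/5}).\tag{9}$$

*Comparison.* Suppose that a monomial contains both $\xi_{i,p}$ and $\xi_{i',p}$ with $i\ne i'$. It vanishes on $G$. It also vanishes at every integer $n$, since $p\nmid h_i-h_{i'}$.

Any other monomial of modulus $d$, evaluated at $n$, is the indicator of one residue class modulo $d$. This class is reduced, since no prime of $\mathcal P$ divides any $h_i$. By (8), the conditional expectation of the monomial is $\prod_{p\mid d}(p-\delta)^{-1}$.

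Grouping the monomials by modulus and applying (2) and (9), we bound the total error by $X\exp(x^{1/5}-x^{1/4})=o(X)$. ∎

*Proof of Proposition 6.* Let $\mathcal C$ be the set of $n\in\mathcal A$ for which every $n+h_i$ is divisible by a prime of $\mathcal P$. By Lemmas 9 and 10, inequality (7) and Cauchy–Schwarz,

$$\frac X2\le\sum_{n\in\mathcal A}\Phi[n]\le\sum_{n\in\mathcal C}R[n]^2\le|\mathcal C|^{1/2}\big(3X\exp(e^L)\big)^{1/2}.$$

Since $L\le2M\lambda$ and $C_0=3M$, we obtain

$$|\mathcal C|\ge\tfrac1{12}X\exp(-e^L)\ge X\exp(-e^{C_0\lambda}).\qquad∎$$

## 3. Proofs of the main results

We keep the notation $x=\log N$. Since $c_0C_0\le\frac12$, the count in Proposition 6 is always at least $Xe^{-\sqrt x}$.

### 3.1. Two sets satisfying (2)

**Integers coprime to $q$.** Let $I$ consist of $N$ consecutive integers, and let $q\le N$. Let $Q\le N^{1/5}$ be coprime to $q$, with all its prime factors at most $x$. For any integer $b$, take

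$$\mathcal A=\{n\in I:(n,q)=1,\ n\equiv b\ (\mathrm{mod}\ Q)\},\qquad X=\frac{N\varphi(q)}{qQ},\qquad\delta=0,\quad r=q.\tag{10}$$

Every $d$ in (2) is coprime to $qQ$. By Möbius inversion, the number of elements of $\mathcal A$ in a class modulo $d$ is

$$\sum_{e\mid q}\mu(e)\Big(\frac N{eQd}+O(1)\Big)=\frac Xd+O(2^{\omega(q)}).$$

The left side of (2) is thus at most $N^{1/4+o(1)}$, while $X\ge N^{4/5-o(1)}$. So (2) holds.

**Primes.** We use the Bombieri–Vinogradov theorem with a possible exceptional prime removed; see [9, §6, proof of Theorem 3.2]. It states that there is an absolute $c_1>0$ such that, for every large $N$, some $r\le N$, equal to $1$ or to a prime, satisfies

$$\sum_{\substack{d\le N^{1/3}\\(d,r)=1}}\max_{(a,d)=1}\Big|\pi(N;d,a)-\frac{\pi(N)}{\varphi(d)}\Big|\ll Ne^{-c_1\sqrt x}.\tag{11}$$

Let $Q$ be the product of the primes $p\le x^{1/4}$ not dividing $r$, so that $Q\le4^{x^{1/4}}$. For $(b,Q)=1$, take

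$$\mathcal A=\{p\le N:p\equiv b\ (\mathrm{mod}\ Q)\},\qquad X=\frac{\pi(N)}{\varphi(Q)},\qquad\delta=1.\tag{12}$$

Applying (11) to the moduli $Qd$ gives (2).

### 3.2. Proof of Theorem 3

In case (a) let $r=q$, and in case (b) let $r$ be as in (11). Let $Q$ be the product of the primes $p\le x^{1/4}$ not dividing $r$. For a class $b$ modulo $Q$, put

$$S(b)=\{h\in\mathcal H:(b+h,Q)=1\}.$$

In case (a), choose $b$ uniformly from all classes. By Mertens' theorem,

$$\Pr(h\in S(b))=\frac{\varphi(Q)}Q\ll\frac{q}{\varphi(q)\log x}.$$

In case (b), choose $b$ uniformly from the reduced classes. Since $r$ has at most one prime factor,

$$\Pr(h\in S(b))=\prod_{p\mid Q,\ p\nmid h}\Big(1-\frac1{p-1}\Big)\ll\frac{|h|}{\varphi(|h|)\log x}.$$

In both cases $\mathbb E|S(b)|\ll\lambda x/\log x$. By Markov's inequality, there is an absolute $K\ge1$ such that at least half of the classes considered satisfy $|S(b)|\le K\lambda x/\log x$.

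Take $c=c_0/K$. For each of these classes, apply Proposition 6 with parameter $K\lambda$ to the shifts $S(b)$ and the set (10) or (12). For $h\in\mathcal H\setminus S(b)$, the integer $n+h$ already has a prime factor dividing $Q$.

Put $Z=N\varphi(q)/q$ in case (a) and $Z=\pi(N)$ in case (b). Summing over $b$, we obtain at least

$$\tfrac12Z\exp(-e^{C_0K\lambda})\ge N^{1-o(1)}$$

integers $n$ of the required kind for which every $n+h$, $h\in\mathcal H$, is divisible by a prime at most $N^{1/100}$.

Such an $n$ is good unless $|n+h|\le N^{1/100}$ for some $h$. This excludes at most $3|\mathcal H|N^{1/100}$ integers, fewer than half of those found. The theorem follows with $C=C_0K+1$. ∎

### 3.3. Proof of Theorem 1

Take $N=q$, the interval $-q<n\le0$, and

$$H=\Big\lceil\lambda\frac{\varphi(q)}q\log q\Big\rceil,\qquad\mathcal H=\{q,2q,\dots,Hq\}.$$

Since $\frac{\varphi(q)}q\log q\to\infty$, we have $H\le2\lambda\frac{\varphi(q)}q\log q\le q$ for large $q$. Theorem 3(a), with $2\lambda$ in place of $\lambda$, gives at least $\exp(-e^{2C\lambda})\varphi(q)$ good integers $n$ coprime to $q$.

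For each of them, $n+q,\dots,n+Hq$ are exactly the integers in $[1,Hq]$ congruent to $n$ modulo $q$. All are composite, so

$$p(q,n)>Hq\ge\lambda\varphi(q)\log q.$$

This proves the first assertion after renaming the constants. For the second, take $\lambda=c\log_2q$ and use $\varphi(q)\log_2q\gg q$. ∎

### 3.4. Proof of Theorem 2

We precede Proposition 6 with an Erdős–Rankin sieve, arranged as in [7, 12]. Let $N=q$ and $x=\log q$. For a small absolute constant $\eta>0$, put

$$w=(\log x)^3,\qquad y=\exp\Big(\frac{3\log x\log_3x}{4\log_2x}\Big),\qquad
H=\Big\lfloor\eta\,\frac{\varphi(q)}q\,\frac{x(\log x)^2\log_3x}{(\log_2x)^2}\Big\rfloor.$$

The hypothesis says that $\omega(q)\le y^{2/3}$. Let $Q$ be the product of the primes $p\le x/10$ not dividing $q$. Then $Q\le4^{x/10}\le N^{1/5}$. We choose a class $b$ modulo $Q$ in two stages.

First set $b\equiv0\pmod p$ for each $p\mid Q$ with $p\le w$ or $p>y$. Such a prime divides $b+jq$ exactly when it divides $j$. An integer $1\le j\le H$ divisible by none of these primes falls into one of three cases.

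* **All prime factors of $j$ are at most $y$.** Put $u=\log H/\log y$. By [2], the number of such integers up to $H$ is $Hu^{-(1+o(1))u}$ when $u\to\infty$ and $y\ge(\log H)^2$. Here this equals $H(\log x)^{-4/3+o(1)}\le H/\log x$.
* **Some prime $p>y$ divides both $j$ and $q$.** There are at most $H\omega(q)/y\le H/\log x$ such $j$.
* **We have $j=mp$ with a prime $p>x/10$.** Then $m<10H/x\le w$, so every prime factor of $m$ divides $q$. Each $m$ allows $\ll H/(m\log x)$ choices of $p$.

The number of remaining $j$ is therefore

$$\ll\frac H{\log x}\prod_{p\mid q,\ p\le w}\Big(1-\frac1p\Big)^{-1}.$$

Next choose $b$ uniformly at random modulo the primes $p\mid Q$ in $(w,y]$. Each remaining $b+jq$ avoids all these primes with probability

$$\prod_{w<p\le y,\ p\nmid q}\Big(1-\frac1p\Big)\ll\frac{\log w}{\log y}\prod_{p\mid q,\ w<p\le y}\Big(1-\frac1p\Big)^{-1}.$$

Hence some $b$ satisfies

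$$\#\{1\le j\le H:(b+jq,Q)=1\}\ll\frac q{\varphi(q)}\,\frac{H\log w}{\log x\log y}\ll\eta x.$$

Choose $\eta$ so that this count is at most $c_0x$. Apply Proposition 6 with $\lambda=c_0\log x$ to the corresponding shifts $jq$ and the set (10), where $I=(-q,0]\cap\mathbb Z$. We obtain at least $q^{4/5-o(1)}$ integers $n\in I$, coprime to $q$, for which each of $n+q,\dots,n+Hq$ has a prime factor at most $q^{1/100}$.

Choose one with $n+q>q^{1/100}$. All $H$ numbers are then composite, so $P(q)>Hq$. This is the asserted bound. ∎

### 3.5. Proofs of the corollaries

*Corollary 4.* Apply Theorem 3(a) with $q=1$, the interval $[1,N]$, and $\mathcal H=\{-b:b\in\mathcal B,\ b\le N\}$. No good $n\in[1,N]$ belongs to $\mathbb P+\mathcal B$, which proves the first assertion.

If $B(N)/\log N$ does not tend to infinity, then some fixed $\lambda\ge1$ satisfies $B(N)\le\lambda\log N$ for infinitely many $N$. The complement of $\mathbb P+\mathcal B$ then has positive upper density. ∎

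*Corollary 5.* For (i), apply Theorem 3(b) to $\mathcal H=\{h:1\le|h|\le\lambda\log N\}$. Use the standard bound $\sum_{h\le t}h/\varphi(h)\ll t$ and adjust the constants.

For (ii), take $\mathcal H=\{-m!:m\ge1,\ m!\le N\}$. This set has $O(\log N/\log_2N)$ elements, and each satisfies $|h|/\varphi(|h|)\ll\log_2N$. Theorem 3(b) therefore applies with $\lambda$ an absolute constant. ∎
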